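\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Capa}{\operatorname{Cap}}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\fT}{\mathfrak{T}}
\newcommand{\lr}{\leftrightarrow}

\begin{document}

\title{On the Maximal Displacement of Invasion Percolation and the Number of Trees in the Minimal Spanning Forest}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider invasion percolation and the minimal spanning forest on $\Z^d$, with nearest-neighbor edges and $d\geq 11$, or with sufficiently spread-out edges and $d>6$. We prove that $0$ and $x$ lie in the same tree of the forest with probability of order $\|x\|^{6-d}$. In particular, the forest almost surely has infinitely many trees. This confirms the prediction of Newman and Stein that the forest is disconnected in high dimensions, and the prediction of Jackson and Read that this happens already above dimension six. We also show that the invasion from the origin reaches $x$ with probability of order $\|x\|^{4-d}$, and that its maximal displacement after $n$ steps is of order $n^{1/4}$. Finally, there are trees that cannot be joined with fewer than $\lfloor (d-1)/6\rfloor$ additional edges.
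\end{abstract}

\section{Introduction and Main Results}

The spread of a nearly critical population is well understood when its members do not interact. Lalley and Shao \cite{LS} found the tail of the maximal displacement of a critical branching random walk. Neuman and Zheng \cite{NZ} treated mean offspring number $1+\eps$ with $\eps\to0$. They proved that the maximal displacement, measured in units of $|\eps|^{-1/2}$, converges to that of a super-Brownian motion with drift, and that conditionally on extinction the limit has an exponential tail. Their motivation was the spatial SIR epidemic \cite{LPZ}, for which a branching random walk is only an upper envelope. The set of sites that such an epidemic eventually infects is a percolation cluster.

For percolation in high dimensions, what is known depends on the sign of $p-p_c$. At criticality, Kozma and Nachmias \cite{KN} proved that the maximal displacement has a tail of order $r^{-2}$, and Blanc-Renaudie and Hutchcroft \cite{BH} recently obtained super-Brownian limits. The slightly subcritical tail was found in \cite{CHS,HMS}. The slightly supercritical case is harder. It was analyzed on a class of nonamenable graphs by Hutchcroft \cite{Hut1}, and diffusivity and metric exponents on $\Z^d$ were recently studied by Gu, Hutchcroft and Li \cite{GHL}. See also \cite{DERST} for fixed $p>p_c$ on general transitive graphs.

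In this paper, we study \emph{invasion percolation} \cite{WW,CCN}. The edges carry independent uniform labels, and a growing set of vertices repeatedly absorbs its boundary edge of smallest label. One may think of an epidemic whose transmission probability is raised, each time it is about to die, just enough to infect one more site. The process passes through every slightly supercritical regime, and its own past determines when it does so. On regular trees it was described by Angel, Goodman, den Hollander and Slade \cite{AGHS}.

The union of the invasion trees from all vertices is the \emph{minimal spanning forest}, the infinite-volume version of the minimal spanning tree. The basic question about this forest is whether it is connected. For the uniform spanning forest, Pemantle \cite{Pem} proved that this is so exactly when $d\le4$. The minimal spanning forest is connected on $\Z^2$ \cite{CCN,AM} and on two-dimensional slabs \cite{NTW}. Newman and Stein \cite{NS94,NS96} predicted that invasion clusters are four-dimensional when $d$ is large, and hence that the forest has one tree for $d<8$ and infinitely many for $d>8$. Jackson and Read \cite{JR} argued that the trees are six-dimensional and that the threshold should be $6$. See \cite{LPS} for the general theory. To our knowledge, the forest had not been shown to be disconnected on $\Z^d$ for any $d$.

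\medskip
\textbf{The model:} Fix $d>6$ and an integer $R\geq1$. Join $x,y\in\Z^d$ by an edge when $0<\|x-y\|_1\le R$, and let $\Delta$ be the degree of this graph. Let $(U_e)$ be independent labels, uniform on $(0,1)$. An edge is \emph{$p$-open} if $U_e\le p$, and the components of the $p$-open edges are the \emph{$p$-clusters}. Let $p_c$ be the critical probability, and let $\tau(x,y)$ be the probability that $x$ and $y$ lie in the same $p_c$-cluster. With $\|x\|=\|x\|_\infty$ and $\br{x}=\max(\|x\|,1)$, our only assumption is
\begin{equation}\label{T}
\tau(x,y)\asymp\br{x-y}^{2-d}.
\end{equation}
It is known to hold when $R=1$ and $d\geq11$ \cite{Hara,FH}, and when $d>6$ and $R$ is large enough \cite{HHS}.

The invasion from $x$ starts with $I_1(x)=\{x\}$. To obtain $I_{n+1}(x)$, take the edge of smallest label that leaves $I_n(x)$ and add its outer endpoint. This edge and this vertex are then said to be \emph{invaded}. The invaded edges form the invasion tree of $x$, whose vertex set is $I(x)=\bigcup_nI_n(x)$. The minimal spanning forest is the union of all invasion trees, and $\fT(x)$ denotes its component containing $x$.

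\paragraph{Notation.} Constants $c,C>0$ may change from line to line. They depend only on $d$, $R$ and any subscripts, and $\asymp$ means that the ratio lies between two such constants. We omit the starting vertex when it is the origin.

\medskip
Our main result gives the two-point function of the forest.

\begin{theorem}\label{thm:forest}
Assume that $d>6$ and that \eqref{T} holds. Then
\[
P\big(x\in\fT(0)\big)\asymp\br{x}^{6-d},\qquad x\in\Z^d.
\]
In particular, the minimal spanning forest almost surely has infinitely many trees.
\end{theorem}

\begin{remark}
The theorem is unconditional for the nearest-neighbor lattice with $d\geq11$, and for sufficiently spread-out lattices with $d\geq7$. On the latter, the threshold is therefore not $8$. We prove nothing for $d\le6$.
\end{remark}

\begin{remark}
Newman and Stein \cite{NS94,NS96} showed that the ground states of their highly disordered spin glass are indexed by a choice of one sign for each tree. Hence that model has uncountably many ground states on $\Z^d$ for $d\geq11$.
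\end{remark}

The next theorem describes a single invasion. Let $M_n=\max\{\|z\|:z\in I_n\}$ be its maximal displacement after $n$ steps.

\begin{theorem}\label{thm:inv}
Assume that $d>6$ and that \eqref{T} holds.
\begin{itemize}
\item[(i)] $P(x\in I)\asymp\br{x}^{4-d}$ for $x\in\Z^d$.
\item[(ii)] For all $n\geq2$ and $t\geq1$,
\[
P\big(t^{-1}n^{1/4}\le M_n\le t\,n^{1/4}\big)\geq1-C/t.
\]
Moreover, $\log M_n/\log n\to1/4$ almost surely.
\end{itemize}
\end{theorem}

\begin{remark}
Part (i) confirms the dimension predicted in \cite{NS94}. It shows that two \emph{independent} invasions have a finite expected intersection exactly when $d>8$. Two invasions that use the same labels behave differently. They can come into contact at distance $r$ without merging, because the label of the edge between them must also exceed $p_c$ by at most about $r^{-2}$. This factor changes $8$ into $6$.
\end{remark}

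Finally, let $N(x,y)$ be the smallest number of edges outside the forest on a path from $x$ to $y$.

\begin{theorem}\label{thm:sep}
Assume that $d>6$ and that \eqref{T} holds. If $k\geq0$ is an integer and $6(k+1)<d$, then
\[
P\big(N(0,x)\le k\big)\le C\br{x}^{6(k+1)-d}.
\]
Consequently, $\sup_{x,y}N(x,y)\geq\lfloor(d-1)/6\rfloor$ almost surely.
\end{theorem}

\begin{remark}
For the uniform spanning forest the supremum equals $\lfloor(d-1)/4\rfloor$ \cite{BKPS}. We expect equality in Theorem \ref{thm:sep} as well, but we prove only the lower bound.
\end{remark}

The proofs have two parts. We first show that the invasion reaches the infinite $(p_c+\eps)$-cluster after about $\eps^{-2}$ steps and within distance about $\eps^{-1/2}$. These are the scales of a near-critical branching random walk. We then turn these moment bounds into pointwise bounds by means of a convolution inequality. The inequality holds separately for each of several disjoint invasions. This gives a product bound, which plays the role of the BK inequality.

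\paragraph{Organization of the paper:}
Section \ref{sec:prelim} collects known results. In Section \ref{sec:hit}, we show that an invasion of large capacity is unlikely to miss the infinite cluster. Section \ref{sec:tight} contains the moment bounds, and Section \ref{sec:conv} the convolution inequality and the product bound. Theorem \ref{thm:inv} is proved in Section \ref{sec:inv}, and Theorems \ref{thm:forest} and \ref{thm:sep} in Section \ref{sec:forest}.

\section{Preliminaries}\label{sec:prelim}

Let $\eps_0=\min(p_c,1-p_c)/2$ and $p_0=p_c+\eps_0$. For a set $K$, let $\partial K$ be the set of oriented edges $(a,b)$ with $a\in K$ and $b\notin K$. A path is \emph{off $K$} if it has no vertex in $K$. Besides the Harris and BK inequalities and Russo's formula, we use the following results.

\begin{itemize}
\item[(F1)] \cite[Theorems 1.1 and 1.2]{HMS} There is $c_1>0$ such that for $0\le\eps\le\eps_0$, the $(p_c-\eps)$-cluster of $0$ contains $z$ with probability at most $Cg_\eps(z)$, where
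\[
g_\eps(z)=\br{z}^{2-d}e^{-c_1\sqrt\eps\br{z}}.
\]
It reaches distance $r\geq1$ with probability at most $Cr^{-2}e^{-c\sqrt\eps r}$. Hence its mean size is at most $C/\eps$, and all $p_c$-clusters are almost surely finite.

\item[(F2)] \cite{BA} The $(p_c+\eps)$-cluster of $0$ is infinite with probability at most $C\eps$. (The hypothesis of \cite{BA} is the triangle condition, which follows from \eqref{T}.)

\item[(F3)] \cite{AN} Let $D$ be the $p$-cluster of $y$, let $\chi=E|D|$, and let $\tau_p$ be the two-point function. Then $P(x,x'\in D)\le\sum_w\tau_p(y,w)\tau_p(w,x)\tau_p(w,x')$, and $E|D|^k\le(2k-3)!!\,\chi^{2k-1}$ for $k\geq2$.

\item[(F4)] \cite{DCT} If $W$ is finite and $a\in W$, then
\[
\sum_{(x,x')\in\partial W}P(a\lr x\text{ by a $p_c$-open path in }W)\geq1.
\]

\item[(F5)] \cite[Section 3]{LPS} If $x$ and $y$ lie in the same tree of the forest, then $I(x)$ and $I(y)$ differ by finitely many vertices. Thus $y\in\fT(x)$ if and only if $I(x)\cap I(y)\neq\emptyset$.
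\end{itemize}

Let $G$ be the Green function of simple random walk on $\Z^d$, so that $G\asymp\tau$. A finite set $K$ has a capacity $\Capa(K)\le|K|$, which increases with $K$. It carries an equilibrium measure $\mu_K$, of total mass $\Capa(K)$, such that
\begin{equation}\label{eq:eqm}
\sum_{a\in K}\mu_K(a)G(a,z)\le1\qquad\text{for all }z;
\end{equation}
see \cite[Chapter 6]{LL}. The variational formula for capacity, and the bound $\sum_{z\in K}G(y,z)\le C|K|^{2/d}$, give
\begin{equation}\label{eq:var}
\Capa(K)\geq\frac{|K|^2}{\sum_{x,y\in K}G(x,y)}\geq c|K|^{1-2/d}.
\end{equation}
We also use the standard estimate
\begin{equation}\label{eq:riesz}
\sum_z\br{z}^{\alpha-d}\br{x-z}^{\beta-d}\le C_{\alpha,\beta}\br{x}^{\alpha+\beta-d},\qquad \alpha,\beta>0,\quad\alpha+\beta<d.
\end{equation}

Each time a vertex is invaded, list those of its edges that are not yet listed, in a fixed order. This produces a sequence $e_1,e_2,\dots$ in which each edge is determined by the labels of the earlier ones. Hence $U_{e_1},U_{e_2},\dots$ are independent and uniform. The edges incident to $I_n$ form an initial segment of the list, of length at most $\Delta n$.

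Call an invaded vertex a \emph{$p$-root} if it is the starting vertex, or if it is invaded through an edge of label greater than $p$. Let $y$ be a $p$-root and let $H$ be the set invaded before $y$. All edges of $\partial H$ have labels greater than $p$. This has two consequences.

\begin{itemize}
\item[(I1)] The invasion continues inside the $p$-cluster of $y$, using only $p$-open edges, exactly as the invasion from $y$ does. If this cluster is finite, it is exhausted before the next $p$-root is invaded. If it is infinite, the invasion never leaves it.
\item[(I2)] Given the labels of the edges incident to $H$, this cluster is distributed as the $p$-cluster of $y$ in the graph with $H$ deleted. It is therefore stochastically contained in an unconditioned $p$-cluster of $y$.
\end{itemize}
In particular, $I(x)$ is almost surely a union of $p_c$-clusters.

For $0<\eps\le\eps_0$, let $\cC_\eps$ be the set of vertices in infinite $(p_c+\eps)$-clusters, and define
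\[
K_\eps(x)=I(x)\setminus\cC_\eps,\qquad K_0(x)=I(x).
\]
By (I1), $K_\eps(x)$ is the set invaded before the first visit to $\cC_\eps$. We will see in Proposition \ref{prop:hit} that it is finite. Let $X_\eps(x)$ be the first invaded vertex of $\cC_\eps$. It is the last $(p_c+\eps)$-root, and all edges of $\partial K_\eps(x)$ have labels greater than $p_c+\eps$. Let $J_\eps(x)$ be the number of $(p_c+\eps)$-roots, and let $\rho_\eps(x)$ be the largest distance from $x$ to a point of $K_\eps(x)\cup\{X_\eps(x)\}$. By (F2), $K_\eps(x)$ increases almost surely to $I(x)$ as $\eps\downarrow0$.

\section{A Hitting Estimate}\label{sec:hit}

For a finite set $K$, let $T(K)$ be the number of edges $(a,b)\in\partial K$ such that $b$ is joined to infinity by an open path off $K$. The following lemma bounds $T(K)$ from below for an arbitrary set $K$. Its proof adapts the differential inequality of Duminil-Copin and Tassion \cite{DCT}.

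\begin{lemma}\label{lem:touch}
For percolation with parameter $p_c+\eps$, where $0<\eps\le\eps_0$, and for every finite set $K$,
\[
P\big(T(K)\le c\,\eps\Capa(K)\big)\le\exp\big(-c\,\eps^2\Capa(K)\big).
\]
\end{lemma}

\begin{proof}
Write $P_t$ and $E_t$ for percolation with parameter $1-e^{-t}$, and define $t_c$ by $p_c=1-e^{-t_c}$. We first prove that
\begin{equation}\label{eq:mean}
E_tT(K)\geq c(t-t_c)\Capa(K),\qquad t_c\le t\le t_c+1.
\end{equation}

Let $\Lambda$ be a box containing $K$ and its neighbors. Let $O$ be the set of vertices joined to $\Lambda^c$ by open paths off $K$, with $\Lambda^c\subset O$, and put $V=\Lambda\setminus(K\cup O)$. Let $T_\Lambda$ be the number of edges from $K$ to $O$, and let $f(t)=E_tT_\Lambda$. An edge is closed and pivotal for $\{b\in O\}$ exactly when it joins $O$ to a vertex that is connected to $b$ in $V$. Given $O$, the edges within $V$ still have law $P_t$. Russo's formula therefore gives $f'(t)=E_t\,S_t(O)$, where
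\[
S_t(O)=\sum_{(a,b)\in\partial K}\ \sum_{\substack{(x,x')\text{ edge}\\ x\in V,\ x'\in O}}P_t(b\lr x\text{ in }V),
\]
and $V$ is regarded as fixed inside the last probability.

Apply (F4) to the set $W=K\cup V=O^c$ and a point $a_0\in K$. When $x\in V$, we split a path from $a_0$ to $x$ at its last exit from $K$ and use the BK inequality. This yields
\[
1\le\sum_{\substack{(x,x')\text{ edge}\\ x\in K,\ x'\in O}}\tau(a_0,x)+\sum_{(a,b)\in\partial K}\tau(a_0,a)\sum_{\substack{(x,x')\text{ edge}\\ x\in V,\ x'\in O}}P_{t_c}(b\lr x\text{ in }V).
\]
Integrating against $\mu_K(a_0)$ and using \eqref{eq:eqm}, we get
\[
\Capa(K)\le C\big(T_\Lambda+S_{t_c}(O)\big)\le C\big(T_\Lambda+S_t(O)\big).
\]
Hence $f+f'\geq c\Capa(K)$ for $t\geq t_c$, and so $f(t)\geq c(1-e^{-(t-t_c)})\Capa(K)$. Letting $\Lambda\uparrow\Z^d$ proves \eqref{eq:mean}.

Now define $\delta$ by $p_c+\eps=1-e^{-t_c-2\delta}$. Then $\delta\asymp\eps$ and $2\delta\le1$. Let $(\zeta_e)$ be independent exponential variables of mean one. Open each edge $e$ at time $\zeta_e$, except that an edge of $\partial K$ opens at time $t_c+\delta+\zeta_e$. Let $A_t$ be the set of vertices connected to $K$ at time $t$, and let $h(t)=P(|A_t|<\infty)$.

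Fix $t\in[t_c+\delta,t_c+2\delta]$ and a finite set $D\supset K$, and condition on $A_t=D$. The edges off $D$ then have law $P_t$ at time $t$. The edges of $\partial D$ are closed, and they open independently at rate one. Therefore
\[
h(t)-h(t+s)\geq\sum_DP(A_t=D)\,E_t\big(1-e^{-sT(D)}\big).
\]
Divide by $s$ and let $s\downarrow0$. By Fatou's lemma, \eqref{eq:mean} and the monotonicity of capacity, we have $-h'(t)\geq c\delta\Capa(K)h(t)$ wherever $h$ is differentiable. Since $h$ is positive and nonincreasing, it follows that
\[
h(t_c+2\delta)\le\exp\big(-c\delta^2\Capa(K)\big).
\]
The left side equals $E_{t_c+2\delta}\,e^{-\delta T(K)}$, because $A_{t_c+2\delta}$ is finite exactly when all edges counted by $T(K)$ are closed. Markov's inequality completes the proof.
\end{proof}

Next we show that the invasion cannot touch the infinite cluster in many places without entering it. This is a cluster repulsion inequality in the sense of Pete \cite{Pete} and Hutchcroft \cite{Hut2}. The comparison of fluctuations in the proof goes back to Aizenman, Kesten and Newman \cite{AKN}.

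\begin{proposition}\label{prop:hit}
For $0<\eps\le\eps_0$, $n\geq1$ and $s>0$,
\begin{equation}\label{eq:hit}
P\big(|K_\eps|\geq n,\ \Capa(I_n)\geq s\big)\le3\exp(-c\,\eps^2s^2/n).
\end{equation}
In particular,
\begin{equation}\label{eq:crude}
P(|K_\eps|\geq n)\le3\exp(-c\,\eps^2n^{3/7}).
\end{equation}
\end{proposition}

\begin{proof}
Let $p=p_c+\eps$. We may assume that $s\le n$. The event $\{I_n=K\}$ depends only on edges incident to $K$, while $T(K)$ depends only on edges off $K$. By Lemma \ref{lem:touch}, with $t=c\eps s$,
\[
P\big(T(I_n)\le t,\ \Capa(I_n)\geq s\big)\le e^{-c\eps^2s}\le e^{-c\eps^2s^2/n}.
\]
Since $|K_\eps|\geq n$ means that $I_n\cap\cC_\eps=\emptyset$, it remains to show that
\begin{equation}\label{eq:rep}
P\big(I_n\cap\cC_\eps=\emptyset,\ T(I_n)\geq t\big)\le2e^{-ct^2/n}.
\end{equation}

Let $O$ be the set of vertices joined by $p$-open paths to the complement of a box $\Lambda$, including this complement. Define
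\[
Y_j=\sum_{i\le j}\big(\mathbf 1_{\{U_{e_i}\le p\}}-p\big),
\]
and let $Y_j'$ be the same sum restricted to the edges $e_i$ that are not incident to $O$. Then $Y$ is a martingale. Given $O$ and the labels of the edges incident to it, all other labels are independent and uniform. Hence $Y'$ is a martingale under this conditional law.

Let $j\le\Delta n$ be the number of edges incident to $I_n$. If $I_n\cap O=\emptyset$, then all edges between $I_n$ and $O$ are $p$-closed, and they include those counted by $T(I_n)$. Thus $Y'_j-Y_j\geq p\,T(I_n)$. If moreover $T(I_n)\geq t$, then $Y$ reaches $-pt/2$ or $Y'$ reaches $pt/2$ within $\Delta n$ steps. By the maximal Azuma--Hoeffding inequality, each has probability at most $e^{-ct^2/n}$. Letting $\Lambda\uparrow\Z^d$ gives \eqref{eq:rep}.

Finally, \eqref{eq:crude} follows from \eqref{eq:hit} and \eqref{eq:var}, because $1-4/d\geq3/7$.
\end{proof}

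\section{Tightness}\label{sec:tight}

In this section, we bound all moments of $\eps^2|K_\eps|$, $\eps J_\eps$ and $\sqrt\eps\rho_\eps$. The main step is to prove that $\Capa(I_n)$ is of order $n$. We begin with the case in which few edges of large label are invaded. The notion of a bad vertex below is in the spirit of the regularity theory of \cite{KN}.

\begin{lemma}\label{lem:reg}
There is $c_0>0$ such that, for $0<\delta\le\eps_0$ and $\delta^{-2}\le n\le\delta^{-5/2}$,
\[
P\big(J_\delta\le\delta n,\ \Capa(I_n)<c_0n\big)\le Ce^{-c\delta^2n}.
\]
\end{lemma}

\begin{proof}
Let $q=p_c-\delta$. Let $y_1,y_2,\dots$ be the $q$-roots, let $D_1,D_2,\dots$ be their $q$-clusters, and put $H_i=\bigcup_{j<i}D_j$. The number of $q$-roots in $I_n$ is at most $J_\delta$ plus the number of $j\le\Delta n$ with $U_{e_j}\in(p_c-\delta,p_c+\delta]$. The latter is binomial with mean $2\Delta\delta n$. So on $\{J_\delta\le\delta n\}$, apart from an event of probability $e^{-c\delta n}$, the set $I_n$ is covered by the first $m=\lfloor5\Delta\delta n\rfloor$ clusters.

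Fix $A\geq1$. Call $x\in D_i$ \emph{bad} if
\[
\sum_{x'\in D_i}G(x,x')>A\qquad\text{or}\qquad\sum_{x'\in H_i}G(x,x')>A.
\]
Let $b_i$ be the number of bad vertices of $D_i$ if $|H_i|<n$, and let $b_i=0$ otherwise. Write $E_i$ for expectation given the labels incident to $H_i$, and suppose that $|H_i|<n$.

By (I2), (F3) and (F1),
\[
E_i\sum_{x,x'\in D_i}G(x,x')\le\frac C\delta\sum_{x,x'}\tau(0,x)G(x,x')\tau(x',0)\le\frac C\delta,
\]
where the last sum converges because $d>6$. So the first condition holds for at most $C/(A\delta)$ vertices in expectation.

Let $Z$ be the finite set of all $x\in\Z^d$ that satisfy the second condition. Integrating that condition against $\mu_Z$ gives $A\Capa(Z)\le|H_i|<n$. By (I2) and \eqref{eq:var},
\[
E_i|D_i\cap Z|\le\sum_{x\in Z}\tau(y_i,x)\le C|Z|^{2/d}\le C(n/A)^{2/(d-2)}\le CA^{-2/(d-2)}\delta^{-1}.
\]
In the last step we used $n\le\delta^{-5/2}\le\delta^{-(d-2)/2}$.

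Given a small $\eta>0$, we can therefore choose $A$ so that $E_ib_i\le\eta/\delta$. Put $\lambda=\eta\delta^2$. Since $b_i\le|D_i|$, (F3) with $\chi\le C/\delta$ gives
\[
E_ie^{\lambda b_i}\le1+\frac{\lambda\eta}\delta+\sum_{k\geq2}2^{k-1}\lambda^k\chi^{2k-1}\le\exp(C\eta\lambda/\delta),
\]
where $C$ does not depend on $\eta$. Hence, if $\eta$ is small enough,
\[
P\Big(\sum_{i\le m}b_i\geq n/2\Big)\le\exp(-\lambda n/2+5C\Delta\eta\lambda n)\le e^{-\lambda n/4}.
\]
Outside the exceptional events, $I_n$ contains a set $D$ of at least $n/2$ vertices that are not bad. Charging each pair in different clusters to its later vertex, we find that $\sum_{x,x'\in D}G(x,x')\le3A|D|$. By \eqref{eq:var}, $\Capa(I_n)\geq n/(6A)$.
\end{proof}

The hypothesis on $J_\delta$ holds automatically when the invasion starts in $\cC_\delta$. We use this to improve \eqref{eq:crude}.

\begin{lemma}\label{lem:apriori}
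For $0<\eps\le\eps_0$, we have $P(|K_\eps|\geq\eps^{-17/8})\le C\exp(-c\,\eps^{-1/64})$.
\end{lemma}

\begin{proof}
We may assume that $\eps$ is small. Let $u_j=2^j\eps$, let $k$ be the first index with $u_k\geq\eps^{1/4}$, and put $n=\lceil\eps^{-17/8}/2\rceil$. By \eqref{eq:crude},
\[
P(|K_{u_k}|\geq n)\le3\exp(-c\,\eps^{-1/4}).
\]
For $1\le j\le k$, let $m_j=\lceil u_j^{-33/16}\rceil$. If $w\in\cC_{u_j}$, then $J_{u_j}(w)=1$. Lemma \ref{lem:reg} and \eqref{eq:hit}, applied to the invasion from $w$, give
\[
P\big(w\in\cC_{u_j},\ |K_{u_{j-1}}(w)|\geq m_j\big)\le C\exp(-c\,u_j^2m_j)\le C\exp(-c\,\eps^{-1/64}).
\]
With probability at least $1-C\exp(-c\,\eps^{-1/64})$, we have $|K_{u_k}|<n$ and none of these events occurs for $1\le j\le k$ and $\|w\|\le2Rn$.

By (I1), $K_{u_{j-1}}=K_{u_j}\cup K_{u_{j-1}}(w)$ for $w=X_{u_j}$, and $\|w\|\le R|K_{u_j}|$. Also $\sum_jm_j\le C\eps^{-33/16}\le n/2$. Downward induction on $j$ now shows that $|K_{u_{j-1}}|<n+\sum_{i\geq j}m_i$. In particular, $|K_\eps|<3n/2<\eps^{-17/8}$.
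\end{proof}

\begin{proposition}\label{prop:cap}
There is $\alpha>0$ such that $P(\Capa(I_n)<c_0n)\le C\exp(-n^\alpha)$ for all $n$.
\end{proposition}

\begin{proof}
Let $n$ be large, and put $\delta=n^{-2/5}$ and $u=\delta^{2/3}$. At most $|K_u|$ invaded edges have labels greater than $p_c+u$. The invaded edges with labels in $(p_c+\delta,p_c+u]$ are all incident to $K_\delta$. Hence
\[
J_\delta\le1+|K_u|+\#\big\{j\le\Delta|K_\delta|:U_{e_j}\in(p_c,p_c+u]\big\}.
\]
By Lemma \ref{lem:apriori} and a binomial tail bound, with probability at least $1-C\exp(-cn^{1/240})$ the right side is at most
\[
1+\delta^{-17/12}+2\Delta\delta^{-35/24}\le\delta^{-3/2}=\delta n.
\]
Now apply Lemma \ref{lem:reg}, noting that $\delta^2n=n^{1/5}$.
\end{proof}

We can now prove the moment bounds. The displacement is controlled by a change of measure along the exploration, a device also used in \cite{DM}. We write $\|\cdot\|_{L^k}$ for the norm in $L^k(P)$.

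\begin{proposition}\label{prop:mom}
For $0<\eps\le\eps_0$ and $k\geq1$,
\begin{equation}\label{eq:mom}
\big\||K_\eps|\big\|_{L^k}\le C_k\eps^{-2},\qquad\|J_\eps\|_{L^k}\le C_k\eps^{-1},\qquad\|\rho_\eps\|_{L^k}\le C_k\eps^{-1/2}.
\end{equation}
Moreover, for all $n\geq1$,
\begin{equation}\label{eq:small}
P(|K_\eps|<n)\le C\eps\sqrt n.
\end{equation}
\end{proposition}

\begin{proof}
Propositions \ref{prop:hit} and \ref{prop:cap} give $P(|K_\eps|\geq n)\le3e^{-c\eps^2n}+Ce^{-n^\alpha}$. This implies the first bound in \eqref{eq:mom}.

If $u\geq\eps_0/2$, then $J_u$ and $\rho_u$ are at most $1+R|K_{\eps_0/2}|$. By Minkowski's inequality and summation over dyadic levels, it is enough to prove that for $0<u\le\eps_0$, $t\geq1$ and every $k$,
\begin{equation}\label{eq:incr}
P(J_{u/2}-J_u>t/u)\le C_kt^{-k},\qquad P(\rho_{u/2}-\rho_u>t/\sqrt u)\le C_kt^{-k}.
\end{equation}

The difference $J_{u/2}-J_u$ counts the invaded edges with labels in $(p_c+u/2,p_c+u]$. All of them are incident to $K_{u/2}$. So the first probability in \eqref{eq:incr} is at most
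\[
P\big(\Delta|K_{u/2}|>tu^{-2}\big)+P\big(\mathrm{Bin}(\lfloor tu^{-2}\rfloor,u/2)>t/u\big)\le C_kt^{-k}.
\]
This proves the bound on $J_\eps$.

For the second probability, put $p=p_c+u$, $q=p_c-u$ and $n=\lceil\gamma tu^{-2}\rceil$, where $\gamma$ is a small constant. Let $\cE$ be the event that, for one of the first $\lceil t/u\rceil$ $p$-roots $y$, the set $I_n$ contains a vertex of the $p$-cluster of $y$ at distance greater than $t/\sqrt u$ from $y$. The vertices invaded from $X_u$ onward lie in the $p$-cluster of the $J_u$-th root. Therefore
\[
P(\rho_{u/2}-\rho_u>t/\sqrt u)\le P(\cE)+P(|K_{u/2}|\geq n)+P(J_u>t/u).
\]
Under a new law $Q$, let the labels be independent with density $q/p$ on $(0,p]$ and $(1-q)/(1-p)$ on $(p,1)$. The $p$-open edges then form a percolation with parameter $q$. By the argument for (I2) and by (F1),
\[
Q(\cE)\le\lceil t/u\rceil\cdot Cut^{-2}e^{-ct}\le Ce^{-ct}.
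\]
The event $\cE$ is determined by $U_{e_1},\dots,U_{e_{\Delta n}}$. The likelihood ratio of these labels has second moment $\big(1+\frac{(p-q)^2}{q(1-q)}\big)^{\Delta n}$ under $Q$. By the Cauchy--Schwarz inequality, $P(\cE)\le e^{Cu^2n}Q(\cE)^{1/2}$, which is at most $Ce^{-ct}$ if $\gamma$ is small enough. This proves \eqref{eq:incr}.

Finally, $|K_\eps|<n$ means that some $(p_c+\eps)$-root in $I_n$ belongs to $\cC_\eps$. By (I2) and (F2), this has probability at most $C\eps$ times the expected number of such roots in $I_n$. With $\delta=\eps_0/\sqrt n$, that expectation is at most $EJ_\delta+\Delta n\delta\le C\sqrt n$.
\end{proof}

\section{A Convolution Inequality}\label{sec:conv}

For $z\in I(x)$, let $I(x;z)$ be the set invaded from $x$ up to and including $z$. It is determined by the labels incident to $I(x;z)\setminus\{z\}$. Given $m\geq1$, points $x_i,z_i\in\Z^d$ and levels $u_i\in[0,\eps_0]$, define
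\begin{equation}\label{eq:F}
F=P\big(z_i\in K_{u_i}(x_i)\text{ for all }i\le m,\text{ and the sets }I(x_i;z_i)\text{ are pairwise disjoint}\big).
\end{equation}
This is nonincreasing in each $u_i$. For $m=0$ we put $F=1$. The goal of this section is to bound $F$ by a product of the functions
\[
\Phi_\eps(z)=\br{z}^{4-d}\big(1+\eps\br{z}^2\big)^{-2}.
\]

We will use the following consequence of Fubini's theorem. Let $f_1,\dots,f_l$ be distinct edges, let $\cB$ be an event, and let $\cE(\mathbf v)$, $\mathbf v\in\mathbb R^l$, be events. Suppose that whenever a labelling in $\cB$ has $U_{f_i}=p_c+v_i$ for all $i$, every labelling obtained by moving these $l$ labels into $(p_0,1)$ belongs to $\cE(\mathbf v)$. Then
\begin{equation}\label{eq:fubini}
P(\cB)\le(1-p_0)^{-l}\int P(\cE(\mathbf v))\,d\mathbf v,
\end{equation}
where the integral is over the values of $\mathbf v$ that are possible on $\cB$.

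\begin{lemma}\label{lem:conv}
Fix $j\le m$ and all variables in \eqref{eq:F} except $u_j$ and $z_j$. Write $F_\eps(z)$ for the value of $F$ at $u_j=\eps$ and $z_j=x_j+z$. Let $F'$ be the probability \eqref{eq:F} with the index $j$ omitted. Then, for $0<\eps\le\eps_0$,
\[
F_\eps(z)\le CF'g_\eps(z)+C\sum_wg_\eps(z-w)\int_0^{\eps_0}F_{\eps\vee u}(w)\,du.
\]
\end{lemma}

\begin{proof}
We may assume that $x_j=0$. Put $q=p_c-\eps$ and $\Gamma=\bigcup_{i\neq j}I(x_i;z_i)$, and let $\mathcal A$ be the event that defines $F'$.

Suppose that the event defining $F_\eps(z)$ occurs. Let $v$ be the last $q$-root invaded from $0$ no later than $z$, and let $H$ be the set invaded before $v$. By (I1), $v$ is joined to $z$ by a $q$-open path in $I(0;z)\setminus H$, and this path is off $H\cup\Gamma$. If $v\neq0$, let $(w,v)$ be the edge through which $v$ is invaded. Then the following event $\cB_{w,v}$ occurs:
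\begin{quote}
$\mathcal A$ holds, the invasion from $0$ enters $v$ through the edge $(w,v)$, this edge has label greater than $q$, $w\notin\cC_\eps$, and $I(0;v)\cap\Gamma=\emptyset$.
\end{quote}
Fix $w$ and $v$, decompose according to the values of $\Gamma$ and $H$, and condition on the labels incident to $\Gamma\cup H$. The other labels remain independent and uniform. The only requirements of $\cB_{w,v}$ that are still undecided are that $w\notin\cC_\eps$, and that $z_i\notin\cC_{u_i}$ for those $i\neq j$ with $u_i>0$. These are increasing in the remaining labels. The existence of a $q$-open path from $v$ to $z$ off $\Gamma\cup H$ is decreasing in them. The case $v=0$ is the same, with $H=\emptyset$ and $\mathcal A$ in place of $\cB_{w,v}$. The Harris inequality and (F1) therefore give
\begin{equation}\label{eq:harris}
F_\eps(z)\le CF'g_\eps(z)+C\sum_{(w,v)\text{ edge}}g_\eps(z-v)P(\cB_{w,v}).
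\end{equation}

Now take a labelling in $\cB_{w,v}$, let $p_c+u$ be the label of $e=(w,v)$, and move this label into $(p_0,1)$. The sets $I(x_i;z_i)$, $i\neq j$, do not change, since they contain neither endpoint of $e$. The set $I(0;w)$ does not change, since it does not contain $v$ and has $w$ as its last vertex. None of the sets $\cC_{\eps'}$, $\eps'\le\eps_0$, increases. In addition, $e$ had the smallest label in $\partial H$. So if $u>0$, all edges of $\partial H$ are now closed at level $p_c+u\wedge\eps_0$, and $w\notin\cC_{u\wedge\eps_0}$.

The new labelling thus lies in the event that defines $F_{\eps\vee(u\wedge\eps_0)}(w)$. By \eqref{eq:fubini} and monotonicity,
\[
P(\cB_{w,v})\le C\int_{-\eps}^{1}F_{\eps\vee(u\wedge\eps_0)}(w)\,du\le C\int_0^{\eps_0}F_{\eps\vee u}(w)\,du.
\]
Since $g_\eps(z-v)\le Cg_\eps(z-w)$, the lemma follows from \eqref{eq:harris}.
\end{proof}

The inequality in Lemma \ref{lem:conv} is not a contraction, because we have no control of the constant. The next lemma shows that it nevertheless turns a bound on the total mass into a pointwise bound. Define the weight
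\[
\omega_\eps(z)=\eps^2\big(1+\eps\br{z}^2\big)^d.
\]

\begin{lemma}\label{lem:smooth}
Let $f_\eps:\Z^d\to[0,\infty)$, $0<\eps\le\eps_0$, be nonincreasing in $\eps$. Suppose that for some $s,B>0$ and all $\eps$ and $z$,
\begin{gather}
f_\eps(z)\le s\,g_\eps(z)+B\sum_wg_\eps(z-w)\int_0^{\eps_0}f_{\eps\vee u}(w)\,du,\label{eq:a}\\
\sum_w\omega_\eps(w)f_\eps(w)\le s.\label{eq:b}
\end{gather}
Then $f_\eps(z)\le C_B\,s\,\Phi_\eps(z)$ for all $\eps$ and $z$.
\end{lemma}

\begin{proof}
We may take $s=1$. In this proof, constants may depend on $B$. Fix $\eps_*>0$, and let $A$ be the supremum of $f_\eps(z)/\Phi_\eps(z)$ over $\eps\geq\eps_*$ and $z\in\Z^d$. It is finite by \eqref{eq:b}. Fix $\eps\geq\eps_*$ and $z$, and put
\[
h(w)=\int_0^{\eps_0}f_{\eps\vee u}(w)\,du=\eps f_\eps(w)+\int_\eps^{\eps_0}f_u(w)\,du.
\]
The definition of $A$ and \eqref{eq:b} give, respectively,
\begin{equation}\label{eq:h}
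h(w)\le\frac{2A\br{w}^{2-d}}{1+\eps\br{w}^2},\qquad\sum_w\big(1+\eps\br{w}^2\big)^dh(w)\le\frac2\eps.
\end{equation}

Let $\eta\in(0,1/2)$ and $r=\min(\br{z},\eps^{-1/2})$. Call $w$ \emph{near} if $\br{z-w}\le\eta r$, and \emph{far} otherwise. For near $w$ we have $\br{w}\asymp\br{z}$, and the sum of $g_\eps(z-w)$ over such $w$ is at most $C\eta^2r^2$. Since $r^2\le2\br{z}^2/(1+\eps\br{z}^2)$, the first bound in \eqref{eq:h} yields
\[
\sum_{w\text{ near}}g_\eps(z-w)h(w)\le C\eta^2A\,\Phi_\eps(z).
\]

For the far points, suppose first that $\eps\br{z}^2\geq1$. Then
\[
g_\eps(z-w)\le\frac{C_\eta\,\eps^{(d-2)/2}}{(1+\eps\br{z-w}^2)^{d}}\le C_\eta\,\eps^{(d-2)/2}\,\frac{(1+\eps\br{w}^2)^d}{(1+\eps\br{z}^2)^d}.
\]
By the second bound in \eqref{eq:h}, the far points contribute at most
\[
C_\eta\,\eps^{(d-4)/2}\big(1+\eps\br{z}^2\big)^{-d}\le C_\eta\Phi_\eps(z).
\]

Suppose next that $\eps\br{z}^2<1$, so that $\Phi_\eps(z)\asymp\br{z}^{4-d}$. Split the integral defining $h$ at $u=\eta\br{z}^{-2}$. By \eqref{eq:riesz}, the lower part contributes at most
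\[
\eta\br{z}^{-2}A\sum_w\br{z-w}^{2-d}\br{w}^{4-d}\le C\eta A\br{z}^{4-d}.
\]
For the upper part, \eqref{eq:b} gives $\sum_wf_{\eps\vee u}(w)\le u^{-2}$. Its contribution from far points is therefore at most $(\eta\br{z})^{2-d}\cdot\br{z}^2/\eta=C_\eta\br{z}^{4-d}$.

Finally, $g_\eps\le C\Phi_\eps$. Substituting these bounds into \eqref{eq:a} gives $A\le C_\eta+C\eta A$, where $C$ does not depend on $\eta$. Choose $\eta$ so that $C\eta\le1/2$. The resulting bound on $A$ does not depend on $\eps_*$.
\end{proof}

We now apply Lemma \ref{lem:smooth} to one invasion at a time.

\begin{proposition}\label{prop:prod}
For all $m\geq1$, all $x_i,z_i\in\Z^d$ and all $u_i\in[0,\eps_0]$, the probability \eqref{eq:F} satisfies
\[
F\le C_m\prod_{i=1}^m\Phi_{u_i}(z_i-x_i).
\]
\end{proposition}

\begin{proof}
By monotone convergence, we may assume that all $u_i$ are positive. For $0\le j\le m$, define
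\[
F^{m,j}=\sum_{z_{j+1},\dots,z_m}F\prod_{i>j}\omega_{u_i}(z_i-x_i).
\]
We prove by induction on $j$, for all $m\geq j$ at once, that
\begin{equation}\label{eq:ind}
F^{m,j}\le C_{m,j}\prod_{i\le j}\Phi_{u_i}(z_i-x_i).
\end{equation}
The case $j=m$ is the proposition. For $j=0$, dropping the disjointness requirement gives
\[
F^{m,0}\le E\prod_{i=1}^m\Big[u_i^2\,|K_{u_i}(x_i)|\,\big(1+u_i(1+\rho_{u_i}(x_i))^2\big)^d\Big].
\]
This is bounded, by H\"older's inequality and \eqref{eq:mom}.

For $j\geq1$, regard $F^{m,j}$ as a function $f_\eps(z)$ of $\eps=u_j$ and $z=z_j-x_j$. We apply Lemma \ref{lem:smooth} with $s$ equal to a large constant times $\prod_{i<j}\Phi_{u_i}(z_i-x_i)$. Condition \eqref{eq:b} is the bound \eqref{eq:ind} for $F^{m,j-1}$. To verify \eqref{eq:a}, multiply the inequality of Lemma \ref{lem:conv} by the weights and sum over $z_{j+1},\dots,z_m$. The factor $F'$ then becomes $F^{m-1,j-1}$, which is bounded by the induction hypothesis. This proves \eqref{eq:ind}.
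\end{proof}

\section{Proof of Theorem \ref{thm:inv}}\label{sec:inv}

We first prepare for the lower bounds in this section and the next. Say that $K_\eps(x)$ is \emph{typical} if
\[
\Capa(K_\eps(x))\geq\kappa^{-1}\eps^{-2},\qquad|K_\eps(x)|\le\kappa\eps^{-2},\qquad\rho_\eps(x)\le\kappa\eps^{-1/2}.
\]
We fix $\kappa$ so that this has probability at least $9/10$ for all small $\eps$. Such a $\kappa$ exists by \eqref{eq:mom}, together with \eqref{eq:small} and Proposition \ref{prop:cap} applied with $n$ a small multiple of $\eps^{-2}$.

Let $\tau^K(b,z)$ be the probability of a $p_c$-open path from $b$ to $z$ off $K$. We record two observations.

\begin{itemize}
\item[(L1)] Fix a nonempty finite set $K$ and the labels incident to it. These labels decide whether the invasion from $x$ begins with the set $K$, whether all labels in $\partial K$ exceed $p_c+\eps$, and which vertex $X$ comes next. If the first two conditions hold, then $K_\eps(x)=K$ exactly when $X\in\cC_\eps$. Hence $\{K_\eps(x)=K\}$ is decreasing in the remaining labels. By the Harris inequality, conditioning on it can only increase the probability of a $p_c$-open connection off $K$.

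\item[(L2)] Let $e=(a,b)\in\partial K_\eps(x)$, and lower the label of $e$ to a value below $p_c+\eps$. The new invasion follows the old one until it takes $e$. It takes $e$ before any other edge of $\partial K_\eps(x)$, because those edges have labels greater than $p_c+\eps$. So it leaves the old set $K_\eps(x)$ for the first time through $e$.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{thm:inv} (i)]
The upper bound is Proposition \ref{prop:prod} with $m=1$ and $u_1=0$.

For the lower bound, note that $P(x\in I)\geq\tau(0,x)$. We may therefore assume that $r=\br{x}$ is large. Put $\eps=(4\kappa/r)^2$. If $K=K_\eps$ is typical, then it lies within distance $r/4$ of the origin. For $a_0\in K$, a last-exit decomposition and the BK inequality give
\[
\tau(a_0,x)\le\sum_{(a,b)\in\partial K}\tau(a_0,a)\,\tau^K(b,x).
\]
Integrating against $\mu_K(a_0)$, we obtain
\[
\sum_{(a,b)\in\partial K}\tau^K(b,x)\geq c\Capa(K)\,r^{2-d}\geq cr^{6-d}.
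\]
For an oriented edge $e=(a,b)$, let $\mathcal S_e$ be the event that $e\in\partial K_\eps$ and that $b$ lies in the $p_c$-cluster of $x$. By (L1), $\sum_eP(\mathcal S_e)\geq cr^{6-d}$.

Take a labelling in $\mathcal S_e$, and lower $U_e$ to any value in $(p_c,p_c+\eps)$. The $p_c$-clusters do not change, and that of $x$ is disjoint from the old set $K_\eps$. By (L2), the new labelling belongs to the event $\mathcal S'_e$ that the invasion first enters the $p_c$-cluster of $x$ through $e$. Hence $P(\mathcal S_e')\geq\eps P(\mathcal S_e)$. The events $\mathcal S_e'$ are disjoint, and almost surely each of them implies $x\in I$. Therefore $P(x\in I)\geq c\,\eps r^{6-d}\geq cr^{4-d}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:inv} (ii)]
If $M_n\le r$, then $I$ has at least $n$ points within distance $r$ of the origin. By part (i), $P(M_n\le r)\le Cr^4/n$ for $r\geq1$. Since $M_n\geq1$, this gives $P(M_n<n^{1/4}/t)\le Ct^{-4}$.

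For the other direction, take $\eps=\eps_0/(t\sqrt n)$. By Proposition \ref{prop:mom},
\[
P(M_n>tn^{1/4})\le P(|K_\eps|<n)+\frac{E\rho_\eps^2}{t^2\sqrt n}\le\frac Ct.
\]
The almost sure statement follows from the Borel--Cantelli lemma with $n=2^j$ and $t=j^2$, and from the monotonicity of $M_n$.
\end{proof}

\section{Proofs of Theorems \ref{thm:forest} and \ref{thm:sep}}\label{sec:forest}

The upper bounds in both theorems follow from the next proposition.

\begin{proposition}\label{prop:pairs}
For all $m\geq1$ and $x_i,y_i\in\Z^d$,
\[
P\big(y_i\in\fT(x_i)\text{ for all }i\le m,\text{ and }\fT(x_1),\dots,\fT(x_m)\text{ are distinct}\big)\le C_m\prod_{i=1}^m\br{x_i-y_i}^{6-d}.
\]
\end{proposition}

\begin{proof}
Suppose that the event occurs, and let $S=\{i:y_i\notin I(x_i)\}$. For $i\in S$, (F5) shows that the invasion from $y_i$ enters $I(x_i)$. Let $f_i=(w_i,z_i)$ be the edge through which it first does so, and write its label as $p_c+v_i$. Then $v_i>0$, because $I(x_i)$ is a union of $p_c$-clusters that contains $z_i$ but not $w_i$.

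Consider the sets
\[
I(x_i;y_i)\quad(i\notin S),\qquad I(x_i;z_i)\ \text{ and }\ I(y_i;w_i)\quad(i\in S).
\]
They are pairwise disjoint. For different indices this is because they lie in different trees, and for the same index it follows from the choice of $f_i$. An endpoint of $f_i$ belongs to one of these sets only as its last vertex.

Now move the labels of all the $f_i$ into $(p_0,1)$. None of the sets above changes. Let $H_i$ be the set that was invaded from $y_i$ before $f_i$. Since $f_i$ had the smallest label in $\partial H_i$, all edges of $\partial H_i$ are now closed at level $p_c+v_i\wedge\eps_0$. Thus $w_i\in K_{v_i\wedge\eps_0}(y_i)$ in the new labelling.

By \eqref{eq:fubini} and Proposition \ref{prop:prod}, the probability that the event occurs with given $S$ and given edges $(f_i)_{i\in S}$ is at most
\[
C_m\prod_{i\notin S}\br{x_i-y_i}^{4-d}\ \prod_{i\in S}\Big(\br{z_i-x_i}^{4-d}\int_0^1\Phi_{v\wedge\eps_0}(w_i-y_i)\,dv\Big).
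\]
The integral is at most $C\br{w_i-y_i}^{2-d}$. We sum over the edges $f_i$ using \eqref{eq:riesz}, which applies because $d>6$, and then over $S$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:forest}]
The upper bound is Proposition \ref{prop:pairs} with $m=1$. It shows that for each $k$, any $k$ points that are far from one another lie in distinct trees with probability close to one. Hence there are almost surely infinitely many trees.

We turn to the lower bound. Since $P(x\in\fT(0))\geq\tau(0,x)$, we may assume that $r=\br{x}$ is large. Let $\lambda>1$ be a constant to be chosen, and put
\[
\eps_1=(4\kappa/r)^2,\qquad\eps_2=\lambda\eps_1,\qquad\eps_3=2\eps_2,
\]
\[
K=K_{\eps_1}(0),\qquad K^\circ=K_{\eps_2}(0)\subset K,\qquad K'=K_{\eps_3}(x).
\]
With probability at least $7/10$, all three sets are typical. Suppose that this is the case. Then every point of $K$ is at distance between $r/2$ and $2r$ from every point of $K'$.

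Let $a_0\in K$ and $a_0'\in K'$. Split a path from $a_0$ to $a_0'$ at its first entrance into $K'$, and at its last exit from $K$ before that. The BK inequality gives
\[
\tau(a_0,a_0')\le\sum_{(a,b)\in\partial K}\ \sum_{(a',b')\in\partial K'}\tau(a_0,a)\,\tau^{K\cup K'}(b,b')\,\tau(a',a_0').
\]
Integrating against $\mu_K(a_0)\mu_{K'}(a_0')$, we get
\begin{equation}\label{eq:double}
\sum_{(a,b)\in\partial K}\ \sum_{(a',b')\in\partial K'}\tau^{K\cup K'}(b,b')\geq c\,\eps_1^{-2}\eps_3^{-2}r^{2-d}.
\end{equation}
The terms with $a\in K^\circ$ sum to at most
\[
C|K^\circ|\,|K'|\,r^{2-d}\le C\lambda^{-2}\eps_1^{-2}\eps_3^{-2}r^{2-d}.
\]
We fix $\lambda$ so large that this is at most half of the right side of \eqref{eq:double}.

For oriented edges $e=(a,b)$ and $e'=(a',b')$, let $\mathcal S_{e,e'}$ be the event that
\begin{quote}
the three sets are typical, $e\in\partial K$, $a\notin K^\circ$, $e'\in\partial K'$, and $b$ and $b'$ are joined by a $p_c$-open path off $K\cup K'$.
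\end{quote}
Condition on $K$, $K'$ and the labels incident to $K\cup K'$. This determines whether the sets are typical. It also determines $K^\circ$, which is the set invaded before the last $(p_c+\eps_2)$-root. By (L1), applied to both invasions, the conditioning event is decreasing in the remaining labels. The Harris inequality and \eqref{eq:double} therefore give
\begin{equation}\label{eq:first}
\sum_{e,e'}P(\mathcal S_{e,e'})\geq cr^{10-d}.
\end{equation}

Take a labelling in $\mathcal S_{e,e'}$. Lower $U_e$ to any value in $(p_c,p_c+\eps_1)$, and lower $U_{e'}$ to any value in $(p_c+\eps_2,p_c+\eps_3)$. We keep the names $K$ and $K'$ for the old sets. The $p_c$-cluster $D$ that contains $b$ and $b'$ is unchanged, and it is disjoint from $K\cup K'$. The edge $e'$ is not incident to $K$, and $e$ is not incident to $K'$. By (L2), the new invasion from $0$ first leaves $K$ through $e$, and so it invades all of $D$. Likewise, the new invasion from $x$ first leaves $K'$ through $e'$.

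We claim that the new invasion from $0$ never enters $K'$. It stays in $K$ until it has invaded $a$. Since $a\in K\setminus K^\circ$, the vertex $a$ was in $\cC_{\eps_2}$, and it remains so when labels are lowered. From then on the invasion uses only labels at most $p_c+\eps_2$. All labels in $\partial K'$ are greater than this, which proves the claim.

The new labelling therefore belongs to the following event $\mathcal S'_{e,e'}$:
\begin{quote}
the invasion from $x$ first enters $I(0)$ through $e'=(a',b')$, and the invasion from $0$ first enters the $p_c$-cluster of $b'$ through $e$.
\end{quote}
Hence $P(\mathcal S'_{e,e'})\geq\eps_1\eps_2P(\mathcal S_{e,e'})$. The events $\mathcal S'_{e,e'}$ are disjoint, because the first condition determines $e'$ and the second then determines $e$. Each of them implies $x\in\fT(0)$. By \eqref{eq:first},
\[
P\big(x\in\fT(0)\big)\geq c\,\eps_1\eps_2\,r^{10-d}\geq cr^{6-d}.\qedhere
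\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sep}]
Suppose that $N(0,x)=j\le k$. An optimal path then visits $j+1$ distinct trees. So there are points $0=x_0,y_0,x_1,y_1,\dots,x_j,y_j=x$ such that $y_i\in\fT(x_i)$, the trees $\fT(x_i)$ are distinct, and $y_i$ is adjacent to $x_{i+1}$ for $i<j$. We apply Proposition \ref{prop:pairs} and sum over the intermediate points, using \eqref{eq:riesz} $j$ times. This is allowed because $6(j+1)<d$, and it gives
\[
P\big(N(0,x)=j\big)\le C\br{x}^{6(j+1)-d}.
\]
Summing over $j\le k$ proves the first assertion. For the second, take $k=\lfloor(d-1)/6\rfloor-1$ and let $\|x\|\to\infty$.
\end{proof}

\end{document}
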